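\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title{Tverberg-type theorems up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Colored Tverberg conjecture} of B\'ar\'any and Larman (1992) predicts that $d+1$ color classes of $r$ points each in $\R^d$ contain $r$ disjoint rainbow simplices with a common point. For general $r$, the known bound on the size of the classes is governed by the distance from $r$ to the next prime. We prove that classes of size $r+2d(d+1)$ suffice for every $r$, and that this remains true for continuous maps. The proof uses no group action. It combines Brouwer's theorem with a new result on vertex covers of hypergraphs that depend on a parameter.

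The same result determines the number of sets in the \emph{Quantitative Tverberg theorem} up to an additive constant. Any $2dr+O(d^5)$ convex bodies of volume $1$ in $\R^d$ can be split into $r$ parts whose convex hulls intersect in volume at least $(6d^3)^{-d}$, while $2d(r-1)$ bodies guarantee no positive volume.

Finally, we prove the analogous statement for the diameter, and the Tverberg--Vre\'cica conjecture up to an additive constant.
\end{abstract}

\section{Introduction}

\emph{Tverberg's theorem} \cite{Tverberg} says that any $(d+1)(r-1)+1$ points in $\R^d$ can be partitioned into $r$ parts whose convex hulls have a common point. Like Helly's theorem, it has colorful, topological and quantitative extensions, which are surveyed in \cite{BS}. Their optimal forms are much less understood than those of Helly's theorem. In this paper, we determine the number of points or sets needed in several of them, up to an error that depends only on $d$.

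The \emph{Colored Tverberg problem} originates in the work of B\'ar\'any, F\"uredi, and Lov\'asz \cite{BFL} on halving planes. Given disjoint color classes $C_0,\dots,C_d$, call a set \emph{rainbow} if it has at most one element in each class. Let $t(d,r)$ be the least $t\geq r$ such that any $d+1$ classes of $t$ points in $\R^d$ contain $r$ pairwise disjoint rainbow sets whose convex hulls have a common point. B\'ar\'any and Larman \cite{BL} conjectured that $t(d,r)=r$. They proved this in the plane, and their paper includes a proof of Lov\'asz for $r=2$. \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV92} showed that $t(d,r)\leq 2r-1$ if $r$ is a prime. Blagojevi\'c, Matschke, and Ziegler \cite{BMZ} proved the conjecture whenever $r+1$ is a prime. For other values of $r$, one passes to the next prime, which gives $t(d,r)\leq r+O(r^{0.525})$ by \cite{BHP}. To our knowledge, this is the best general bound so far. Our first theorem removes the dependence of the error on $r$.

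\begin{theorem}\label{thm:colored}
For all positive integers $d$ and $r$, we have $t(d,r)\leq r+2d(d+1)$.
\end{theorem}

For fixed $d$, this improves on the bound coming from the next prime for a set of integers $r$ of density one. We deduce it from the following topological statement.

\begin{theorem}\label{thm:topological}
Let $C_0,\dots,C_d$ be disjoint finite sets, each of size at least $r+2d(d+1)$, and let $\Delta$ be the simplex with vertex set $C_0\cup\dots\cup C_d$. Let $X$ be either $\R^d$ or a compact polyhedron of dimension at most $d$. Then for every continuous map $f:\Delta\to X$, there are $r$ pairwise disjoint rainbow faces of $\Delta$ whose images have a common point.
\end{theorem}

Theorem \ref{thm:topological} also has content if the colors are ignored. The \emph{Topological Tverberg theorem} \cite{BSS,Ozaydin,Volovikov} states that if $r$ is a prime power, then every continuous map from a simplex with $(d+1)(r-1)+1$ vertices to $\R^d$ identifies points of $r$ disjoint faces. For every other $r$, this fails in high dimensions \cite{MW,Frick,BFZ,AKS}. It is conjectured that $(d+1)r$ vertices always suffice, see \cite{BFZ}. An argument for this was proposed in a preprint of Frick and Sober\'on \cite{FS}, but we are not aware of a complete proof. Theorem \ref{thm:topological} shows that $(d+1)r+O(d^3)$ vertices suffice for every $r$.

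\subsection{A quantitative Tverberg theorem}

The starting point of this work was the problem of adding volume to Tverberg's theorem. On the Helly side, the optimal parameters are now known. B\'ar\'any, Katchalski, and Pach \cite{BKP} proved that the Helly number for volume is $2d$. Frankl, Jung, and Tomon \cite{FJT} proved that the fractional Helly number is $d+1$, and Ivanov \cite{Ivanov} proved the colorful version with $2d$ colors.

In the corresponding Tverberg problem, one is given convex bodies of volume $1$, and wants to split them into $r$ parts whose convex hulls intersect in volume $\Omega_d(1)$. Results of this type appear in \cite{DLHRS,SXS,Dillon}. Sarkar, Xue, and Sober\'on \cite{SXS} apply Tverberg's theorem in the space of ellipsoids, which shows that $(\frac{d(d+3)}{2}+1)(r-1)+1$ bodies are enough. In every bound known to us for general bodies, the coefficient of $r$ is at least quadratic in $d$. We show that the correct coefficient is $2d$.

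\begin{theorem}\label{thm:quantitative}
Let $D=d(d+3)/2$, and let $\cF$ be a family of more than $2d\big(r-1+2D(D+1)\big)$ compact convex sets in $\R^d$.
\begin{enumerate}
\item[(i)] If every member of $\cF$ has volume at least $1$, then there is a partition $\cF=\cF_1\cup\dots\cup\cF_r$ such that $\bigcap_{j=1}^r\conv(\bigcup\cF_j)$ has volume at least $(6d^3)^{-d}$.
\item[(ii)] If every member of $\cF$ has diameter at least $1$, then there is a partition $\cF=\cF_1\cup\dots\cup\cF_r$ such that $\bigcap_{j=1}^r\conv(\bigcup\cF_j)$ has diameter at least $(6d^3)^{-1}$.
\end{enumerate}
\end{theorem}

Thus $2dr+O(d^5)$ sets suffice, and the following example shows that $2d(r-1)$ sets do not. Fix $\eta>0$. For each $i\in[d]$ and each sign, take $r-1$ copies of the box
$$K_i^{\pm}=\{x\in\R^d: 0\leq \pm x_i\leq \ell,\ |x_j|\leq\eta \text{ for } j\neq i\},$$
where $\ell$ is so large that the volume and the diameter are at least $1$. In any partition into $r$ parts, some part contains no copy of $K_i^{\pm}$, and the convex hull of this part lies in the halfspace $\pm x_i\leq \eta$. Hence the intersection of the $r$ hulls lies in $[-\eta,\eta]^d$.

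\subsection{Transversal flats}

Tverberg and Vre\'cica \cite{TV} proposed a common generalization of Tverberg's theorem and the Center Transversal theorem \cite{Dolnikov,ZV90}. Let $0\leq m<d$, and let $P_0,\dots,P_m\subset\R^d$ satisfy $|P_i|=(d-m+1)(r_i-1)+1$. They conjectured that each $P_i$ can be split into $r_i$ parts so that a single $m$-flat meets the convex hulls of all parts of all the sets. This is known for $m\in\{0,d-1\}$, and when all $r_i$ are powers of one prime $p$ and $p(d-m)$ is even \cite{Zivaljevic,Vrecica,Karasev}. We prove it for arbitrary $r_i$, at the cost of a bounded number of additional points.

\begin{theorem}\label{thm:flats}
Let $0\leq m<d$ and $D=(m+1)(d-m)$, and let $r_0,\dots,r_m$ be positive integers. Let $P_0,\dots,P_m\subset \R^d$ be finite sets with $|P_i|>(d-m+1)\big(r_i-1+2D(D+1)\big)$. Then each $P_i$ can be partitioned into $r_i$ parts so that some $m$-flat meets the convex hulls of all $r_0+\dots+r_m$ parts.
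\end{theorem}

\subsection{Vertex covers depending on a parameter}

All of these theorems are proved in the same way. For a candidate point, ellipsoid or flat $x$, consider the hypergraph of the small subsets that capture $x$. If the conclusion fails, then this hypergraph has no matching of size $r$, so the vertices of a maximal matching form a small vertex cover. The vertices outside the cover do not capture $x$, and we move $x$ towards them. A fixed point of this motion would be a contradiction.

The difficulty is that a maximal matching may change completely when $x$ is perturbed. Suppose that $x$ ranges over a space of dimension $D$. If matchings are chosen independently at the vertices of a fine triangulation, then $D+1$ of them meet in each simplex, and we lose a factor $D+1$. Our main tool makes this loss additive.

\begin{theorem}\label{thm:cover}
Let $\cE$ be a family of nonempty subsets of a finite set $V$. Let $X$ be a compact polyhedron of dimension at most $D$, and let $X_e\subset X$ be a closed set for each $e\in\cE$. Suppose that $X_{e_1}\cap\dots\cap X_{e_r}=\emptyset$ whenever $e_1,\dots,e_r\in \cE$ are pairwise disjoint. Then there are closed sets $Y_u\subset X$, $u\in V$, such that
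\begin{enumerate}
\item[(a)] $X_e\subset\bigcup_{u\in e}Y_u$ for every $e\in\cE$, and
\item[(b)] for every $x\in X$, the set $\{u\in V:x\in Y_u\}$ is contained in the union of at most $r-1+2D(D+1)$ members of $\cE$.
\end{enumerate}
\end{theorem}

Property (a) says that $\{u:x\in Y_u\}$ is a vertex cover of the hypergraph $\{e:x\in X_e\}$. The closedness of the sets $Y_u$ says that this cover depends upper semicontinuously on $x$.

Two older ideas are related to ours. Making progress with the help of an unused point is the basis of the proofs of Tverberg's theorem in \cite{Tverberg,Roudneff}. Labeling a triangulation by hypergraph edges, in order to apply a fixed point theorem, is the method of Aharoni and Haxell \cite{AH}.

\section{Preliminaries}

We need a few standard facts from combinatorial topology, all of which can be found in \cite{Bjorner}, and two results from convex geometry.

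A space is \emph{$j$-connected} if it is nonempty and every continuous map into it from a sphere $S^i$ with $0\leq i\leq j$ is null-homotopic. In particular, $(-1)$-connected means nonempty. We identify a finite poset $P$ with its order complex, whose simplices are the chains of $P$. For $Q\subset P$ and $p\in P$, we write $Q_{\geq p}=\{q\in Q:q\geq p\}$.

\begin{lemma}[Order homotopy]\label{lemma:order}
If $\varphi,\psi:Q\to P$ are order-preserving maps with $\varphi(q)\leq\psi(q)$ for every $q\in Q$, then $\varphi$ and $\psi$ are homotopic. In particular, a poset with a least element is contractible.
\end{lemma}

\begin{lemma}[Carrier lemma]\label{lemma:carrier}
Let $L$ be a finite simplicial complex of dimension at most $j$. For each simplex $\sigma$ of $L$, let $C(\sigma)$ be a subcomplex of a finite simplicial complex $N$, such that $C(\sigma)\subset C(\tau)$ whenever $\sigma\subset\tau$. Say that a continuous map $g:L\to N$ is \emph{carried} by $C$ if $g(\sigma)\subset C(\sigma)$ for every $\sigma$.
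\begin{enumerate}
\item[(i)] If every $C(\sigma)$ is $(j-1)$-connected, then some map is carried by $C$.
\item[(ii)] If every $C(\sigma)$ is contractible, then any two maps carried by $C$ are homotopic.
\end{enumerate}
\end{lemma}

By the simplicial approximation theorem, the map in (i) can be chosen to be simplicial on a subdivision of $L$. Indeed, a simplicial approximation of $g$ sends each point $x$ into the smallest simplex containing $g(x)$, so it is also carried by $C$.

The next lemma is a simple form of Quillen's fiber lemma \cite{Quillen}. We include the proof.

\begin{lemma}\label{lemma:push}
Let $j\geq 0$, and let $Q\subset P$ be finite posets such that $Q_{\geq p}$ is $(j-1)$-connected for every $p\in P$. Then every continuous map $g:S^j\to P$ is homotopic in $P$ to a map into $Q$.
\end{lemma}

\begin{proof}
We may assume that $g$ is simplicial on a triangulation of $S^j$. For a simplex $\sigma$, let $p_\sigma$ be the least element of the chain $g(\sigma)$. If $\sigma\subset\tau$, then $p_\sigma\geq p_\tau$. Hence Lemma \ref{lemma:carrier}(i) gives a map $h:S^j\to Q$ with $h(\sigma)\subset Q_{\geq p_\sigma}$ for every $\sigma$. Both $g$ and $h$ are carried by the contractible complexes $P_{\geq p_\sigma}$, so they are homotopic.
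\end{proof}

The following fact underlies the proofs of the Center Transversal theorem \cite{Dolnikov,ZV90}.

\begin{lemma}\label{lemma:grassmann}
Let $G$ be the Grassmannian of $(m+1)$-dimensional linear subspaces of $\R^{d+1}$, and let $g_0,\dots,g_m:G\to\R^{d+1}$ be continuous. Then some $L\in G$ contains $g_0(L),\dots,g_m(L)$.
\end{lemma}

\begin{proof}
The orthogonal projections of $g_0(L),\dots,g_m(L)$ to $L^\perp$ form a section of the vector bundle with fiber $(L^\perp)^{m+1}$, whose rank equals $\dim G$. If the $g_i$ are constant and linearly independent, then this section has exactly one zero, and the zero is nondegenerate. Thus the top Stiefel--Whitney class of the bundle is nonzero, and every section has a zero.
\end{proof}

Let $B$ be the Euclidean unit ball of $\R^d$. By John's theorem \cite{John}, every convex body of volume at least $1$ in $\R^d$ contains an ellipsoid of volume at least $d^{-d}$. We also use the \emph{Quantitative Steinitz theorem} of \cite{BKP}, with the polynomial bound of Ivanov and Nasz\'odi.

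\begin{lemma}[Ivanov and Nasz\'odi \cite{IN}]\label{lemma:steinitz}
If $S\subset\R^d$ is compact and $B\subset\conv S$, then there are at most $2d$ points of $S$ whose convex hull contains $\frac{1}{6d^2}B$.
\end{lemma}

This is proved in \cite{IN} for finite $S$. The compact case follows by taking finite subsets whose convex hulls contain $(1-\eta)B$, and letting $\eta\to0$.

\section{Vertex covers depending on a parameter}\label{sect:cover}

In this section, we prove Theorem \ref{thm:cover}. The main step is to show that the matchings which are close to being maximal form a highly connected poset.

We call the members of $\cE$ \emph{edges}. A \emph{matching} is a possibly empty set $M$ of pairwise disjoint edges, and $V(M)$ denotes their union. As the hypergraph will vary with the parameter, we work with two subfamilies $\cR\subset\cA\subset\cE$. The edges of $\cA$ may be used in a matching, and the edges of $\cR$ have to be met by the cover.

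\begin{definition}\label{def:poset}
For $U\subset V$ and an integer $s\geq 0$, let $P(U,s)$ be the set of matchings $M\subset\cA$ with $V(M)\subset U$ that have the following property. There are at most $s$ edges of $\cE$ whose union meets every member of $\cR$ contained in $U\setminus V(M)$. We order $P(U,s)$ by inclusion.
\end{definition}

For every matching $M\subset\cA$ with $V(M)\subset U$, the map $N\mapsto N\setminus M$ is an isomorphism of posets
\begin{equation}\label{eq:link}
\{N\in P(U,s): N\supset M\}\ \cong\ P(U\setminus V(M),s).
\end{equation}

\begin{lemma}\label{lemma:connected}
Let $j\geq-1$ and $s\geq 2(j+1)$. Then $P(U,s)$ is $j$-connected for every $U\subset V$.
\end{lemma}

\begin{proof}
We use induction on $j$, and for fixed $j$, induction on $|U|$. For $j=-1$, take a maximal matching $M$ among the edges of $\cA$ contained in $U$. As $\cR\subset\cA$, no member of $\cR$ lies in $U\setminus V(M)$. Thus $M\in P(U,s)$, and the poset is nonempty.

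Let $j\geq0$. By the induction on $j$, the poset $P(U,s)$ is $(j-1)$-connected, so it remains to show that every continuous map $g:S^j\to P(U,s)$ is null-homotopic. If no member of $\cR$ is contained in $U$, then the empty matching is the least element of $P(U,s)$, and we are done. Otherwise, fix an edge $e=\{u_1,\dots,u_k\}\in\cR$ with $e\subset U$. We deform $g$ until all of its matchings contain $e$, by clearing the vertices of $e$ one at a time. Two observations are needed.

First, by \eqref{eq:link} and the induction on $j$, the poset $\{N\in P(U',2j):N\supset M\}$ is $(j-1)$-connected for every $U'\subset V$ and every matching $M\subset\cA$ with $V(M)\subset U'$. Hence Lemma \ref{lemma:push} gives the following.
\begin{itemize}
\item[$(*)$] For $U'\subset V$ and $s'\geq 2j$, every map $S^j\to P(U',s')$ is homotopic in $P(U',s')$ to a map into $P(U',2j)$.
\end{itemize}

Second, let $U_i=U\setminus\{u_1,\dots,u_i\}$ for $i=0,\dots,k$. Then
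\begin{equation}\label{eq:inclusion}
P(U_i,2j)\subset P(U_i,2j+1)\subset P(U,s).
\end{equation}
Indeed, let $M\in P(U_i,2j+1)$. A member of $\cR$ contained in $U\setminus V(M)$ either meets $e$ or is contained in $U_i\setminus V(M)$. So we may add $e$ to the at most $2j+1$ edges of Definition \ref{def:poset}, and $2j+2\leq s$.

\begin{claim}
For $i=0,\dots,k$, the map $g$ is homotopic in $P(U,s)$ to a map $g_i:S^j\to P(U_i,2j)$.
\end{claim}

\begin{proof}
For $i=0$, this is $(*)$. Suppose that $g_{i-1}$ has been found. For $M\in P(U_{i-1},2j)$, let $\varphi(M)$ be obtained from $M$ by deleting the edge that contains $u_i$, if there is one. Then $V(\varphi(M))\subset U_i$. A member of $\cR$ contained in $U_i\setminus V(\varphi(M))$ either meets the deleted edge or is contained in $U_{i-1}\setminus V(M)$. Therefore $\varphi(M)\in P(U_i,2j+1)$.

The map $\varphi$ is order-preserving and satisfies $\varphi(M)\subset M$. By \eqref{eq:inclusion} and Lemma \ref{lemma:order}, the maps $g_{i-1}$ and $\varphi\circ g_{i-1}$ are homotopic in $P(U,s)$. By $(*)$, the map $\varphi\circ g_{i-1}$ is homotopic in $P(U_i,2j+1)$ to a map $g_i$ into $P(U_i,2j)$. By \eqref{eq:inclusion}, this homotopy also takes place in $P(U,s)$.
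\end{proof}

We have $U_k=U\setminus e$ and $e\in\cA$. Hence $\psi(M)=M\cup\{e\}$ defines an order-preserving map from $P(U_k,2j)$ to
$$Q=\{N\in P(U,s):e\in N\}.$$
As $M\subset\psi(M)$, the maps $g_k$ and $\psi\circ g_k$ are homotopic in $P(U,s)$. By \eqref{eq:link}, the poset $Q$ is isomorphic to $P(U\setminus e,s)$, which is $j$-connected by the induction on $|U|$. Thus $\psi\circ g_k$ is null-homotopic, and so is $g$.
\end{proof}

We now let the hypergraph vary.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
By compactness, there is $\rho>0$ such that no subset of $X$ of diameter at most $\rho$ meets each of $X_{e_1},\dots,X_{e_r}$, for any pairwise disjoint edges $e_1,\dots,e_r$. Let $L$ be a triangulation of $X$ whose simplices have diameter at most $\rho/3$. For a vertex $a$ of $L$, let $\cE_a$ be the set of edges $e$ such that $X_e$ meets some closed simplex containing $a$. For a simplex $\sigma$ of $L$, put
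$$\cR_\sigma=\bigcap_{a}\cE_a\qquad\text{and}\qquad\cA_\sigma=\bigcup_{a}\cE_a,$$
where $a$ runs over the vertices of $\sigma$. The union of the simplices that share a vertex with $\sigma$ has diameter at most $\rho$. Hence every matching in $\cA_\sigma$ has at most $r-1$ edges.

Let $P_\sigma$ be the poset $P(V,2D)$ defined with respect to $\cR_\sigma\subset\cA_\sigma$. It is $(D-1)$-connected by Lemma \ref{lemma:connected}. If $\sigma\subset\tau$, then $\cA_\sigma\subset\cA_\tau$ and $\cR_\sigma\supset\cR_\tau$, so $P_\sigma\subset P_\tau$. Apply Lemma \ref{lemma:carrier}(i) and the remark after it, taking $N$ to be the poset of all matchings in $\cE$. We obtain a subdivision $L'$ of $L$ and a matching $M_b$ for each vertex $b$ of $L'$, such that
\begin{itemize}
\item $M_b\in P_{\sigma(b)}$, where $\sigma(b)$ is the smallest simplex of $L$ containing $b$, and
\item the matchings at the vertices of any simplex of $L'$ form a chain.
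\end{itemize}
By Definition \ref{def:poset}, for each $b$ there is a set $Z_b$ of at most $2D$ edges such that
$$T_b=\bigcup_{e\in M_b\cup Z_b}e$$
meets every member of $\cR_{\sigma(b)}$. Let $\lambda_b:X\to[0,1]$ be the barycentric coordinate of $b$ in $L'$, and define the closed sets
$$Y_u=\bigcup_{b:\,u\in T_b}\Big\{x\in X:\lambda_b(x)\geq \frac1{D+1}\Big\}.$$

To check (a) and (b), fix $x\in X$. Let $\tau'$ be the smallest simplex of $L'$ containing $x$, and let $\tau$ be a simplex of $L$ containing $\tau'$. Then $\lambda_b(x)>0$ only for the at most $D+1$ vertices $b$ of $\tau'$.

Suppose that $x\in X_e$, and choose $b$ with $\lambda_b(x)\geq 1/(D+1)$. Since $b\in\tau$, the simplex $\sigma(b)$ is a face of $\tau$. As $X_e$ meets $\tau$, we get $e\in\cR_\tau\subset\cR_{\sigma(b)}$. Therefore some $u\in e$ lies in $T_b$, and then $x\in Y_u$. This proves (a).

The set $\{u:x\in Y_u\}$ is contained in the union of the sets $T_b$ over the vertices $b$ of $\tau'$. The corresponding matchings $M_b$ form a chain, so together they contain at most $r-1$ edges. The corresponding sets $Z_b$ together contain at most $2D(D+1)$ edges. This proves (b).
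\end{proof}

The following form is convenient when no colors are present. A \emph{probability vector} on $V$ is a family $(h_u)_{u\in V}$ of nonnegative numbers with sum $1$.

\begin{corollary}\label{cor:weights}
In the setting of Theorem \ref{thm:cover}, suppose that every edge has size at most $k$ and that $|V|>k\big(r-1+2D(D+1)\big)$. Then there is a probability vector $(h_u(x))_{u\in V}$, depending continuously on $x\in X$, whose support contains no edge $e$ with $x\in X_e$.
\end{corollary}

\begin{proof}
Let $h_u(x)$ be proportional to $\dist(x,Y_u)$, where the distance from the empty set is taken to be $1$. By (b), these distances are not all zero. By (a), if $x\in X_e$, then $h_u(x)=0$ for some $u\in e$.
\end{proof}

\section{The colored Tverberg theorem}

For $e\subset C_0\cup\dots\cup C_d$, let $\Delta_e$ be the face of $\Delta$ with vertex set $e$.

\begin{proof}[Proof of Theorem \ref{thm:topological}]
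If $X=\R^d$, replace $X$ by a simplex containing $f(\Delta)$. Let $V=C_0\cup\dots\cup C_d$, let $\cE$ be the family of nonempty rainbow sets, and let $X_e=f(\Delta_e)$. Suppose that the theorem fails. Then Theorem \ref{thm:cover} applies with $D=d$, and gives closed sets $Y_u$.

An edge contains at most one element of $C_i$. Thus by (b), each point of $X$ lies in $Y_u$ for at most $r-1+2d(d+1)<|C_i|$ elements $u\in C_i$. In other words, for each $i$, the open sets $X\setminus Y_u$ with $u\in C_i$ cover $X$. Choose a triangulation of $X$ so fine that the closed star of every vertex in its barycentric subdivision $L$ is contained in a member of each of these $d+1$ covers.

Let $b$ be a vertex of $L$. It is the barycenter of an $i$-dimensional simplex for some $i\in\{0,\dots,d\}$. Choose $h(b)\in C_i$ such that the closed star of $b$ is disjoint from $Y_{h(b)}$, and extend $h$ affinely on the simplices of $L$ to a map $h:X\to\Delta$.

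The vertices of a simplex $\tau$ of $L$ are barycenters of simplices of distinct dimensions. Hence they are mapped onto a rainbow set $e(\tau)$. Moreover, $\tau$ is disjoint from $Y_u$ for every $u\in e(\tau)$. By (a), this gives
\begin{equation}\label{eq:miss}
\tau\cap f(\Delta_{e(\tau)})=\emptyset.
\end{equation}

By Brouwer's theorem, the map $h\circ f:\Delta\to\Delta$ has a fixed point $p$. Let $\tau$ be a simplex of $L$ containing $f(p)$. Then $p=h(f(p))\in\Delta_{e(\tau)}$, so $f(p)$ belongs to both $\tau$ and $f(\Delta_{e(\tau)})$. This contradicts \eqref{eq:miss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:colored}]
Apply Theorem \ref{thm:topological} to the affine map that sends the vertices of $\Delta$ to the given points.
\end{proof}

Since each class has at least $r$ points, the $r$ rainbow sets can be enlarged to disjoint sets containing exactly one point of each color.

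\section{Volume and diameter}

In this section, we prove Theorem \ref{thm:quantitative}. As in \cite{SXS}, we represent a possibly degenerate ellipsoid $z+AB$ by the pair $(z,A)$, where $A$ is a positive semidefinite symmetric matrix. These pairs form a convex set of dimension $D=d(d+3)/2$. The point is that in our argument, this large dimension affects only the additive term. The coefficient of $r$ comes from Lemma \ref{lemma:steinitz}. Put $\delta=1/(6d^2)$.

\begin{lemma}\label{lemma:ellipsoids}
Let $n>2d\big(r-1+2D(D+1)\big)$, and let $E_i=z_i+A_iB$ for $i\in[n]$, where the $A_i$ are positive semidefinite. Then there is a convex combination $(z,A)$ of the pairs $(z_i,A_i)$, and there are pairwise disjoint sets $e_1,\dots,e_r\subset[n]$, such that
$$z+\delta AB\subset\conv\bigcup_{i\in e_j}E_i\qquad\text{for every } j\in[r].$$
\end{lemma}

\begin{proof}
We may assume that every $A_i$ is positive definite. Indeed, the general case follows by applying this case to the matrices $A_i+\eta I$, and letting $\eta\to 0$ along a sequence on which the sets $e_j$ are constant and $(z,A)$ converges.

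Let $X$ be the convex hull of the pairs $(z_i,A_i)$. It is a polytope of dimension at most $D$. Let $V=[n]$, let $\cE$ consist of the nonempty subsets of size at most $2d$, and define the closed sets
$$X_e=\Big\{(z,A)\in X: z+\delta AB\subset\conv\bigcup_{i\in e}E_i\Big\}.$$
If the lemma fails, then Corollary \ref{cor:weights} applies with $k=2d$, and gives a continuous probability vector $(h_i(x))_{i\in[n]}$. By Brouwer's theorem, there is $x=(z,A)\in X$ with $x=\sum_i h_i(x)(z_i,A_i)$. Let $J$ be the support of $h(x)$. For every $y\in B$, we have $z+Ay=\sum_i h_i(x)(z_i+A_iy)$, so
$$z+AB\subset\conv\bigcup_{i\in J}E_i.$$
Apply Lemma \ref{lemma:steinitz} after the affine transformation that takes $z+AB$ to $B$. We get at most $2d$ points of $\bigcup_{i\in J}E_i$ whose convex hull contains $z+\delta AB$. Thus $x\in X_e$ for some edge $e\subset J$, which contradicts the choice of $h$.
\end{proof}

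\begin{proof}[Proof of Theorem \ref{thm:quantitative}]
For (i), choose an ellipsoid of volume at least $d^{-d}$ in each member of $\cF$, and apply Lemma \ref{lemma:ellipsoids}. The function $(\det A)^{1/d}$ is concave on positive semidefinite matrices, so $z+AB$ also has volume at least $d^{-d}$. Hence $z+\delta AB$ has volume at least $(\delta/d)^d=(6d^3)^{-d}$.

For (ii), choose a segment of length $1$ in each member of $\cF$. It has the form $z_i+A_iB$ with $A_i=\frac12v_iv_i^{T}$ for a unit vector $v_i$. The matrix $A$ given by Lemma \ref{lemma:ellipsoids} has trace $1/2$, so it has an eigenvalue at least $1/(2d)$. Hence $z+\delta AB$ has diameter at least $\delta/d=(6d^3)^{-1}$.

In both cases, the sets $e_1,\dots,e_r$ define $r$ disjoint subfamilies of $\cF$, and the remaining members can be added to any of them.
\end{proof}

\section{Transversal flats}

\begin{proof}[Proof of Theorem \ref{thm:flats}]
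Identify $\R^d$ with the hyperplane $\R^d\times\{1\}$ of $\R^{d+1}$. Let $G$ be the Grassmannian of Lemma \ref{lemma:grassmann}, which is a compact smooth manifold of dimension $D$. Let $G_i$ be the closed set of those $L\in G$ that meet the convex hulls of some $r_i$ pairwise disjoint subsets of $P_i$. If some $L$ belongs to every $G_i$, then $L\cap(\R^d\times\{1\})$ is the required $m$-flat, as the unused points can be added to any part.

Suppose that $\bigcap_iG_i=\emptyset$. In a sufficiently fine triangulation of $G$, every simplex is disjoint from some $G_i$. Let $X_i$ be the union of the simplices disjoint from $G_i$, so that $X_0,\dots,X_m$ are polyhedra covering $G$.

Fix $i$ with $X_i\neq\emptyset$. We apply Corollary \ref{cor:weights} with $X=X_i$, $V=P_i$, $r=r_i$ and $k=d-m+1$. The edges are the nonempty subsets $e\subset P_i$ of size at most $k$, and $X_e=\{L\in X_i:L\cap\conv e\neq\emptyset\}$. Using the resulting probability vector, define
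$$g_i(L)=\sum_{p\in P_i}h_p(L)\,p\qquad\text{for } L\in X_i.$$
We claim that $g_i(L)\notin L$. Otherwise, the origin lies in the convex hull of the projection of the support of $h(L)$ to the $(d-m)$-dimensional space $L^\perp$. By Carath\'eodory's theorem, this support then contains an edge $e$ with $L\in X_e$, which contradicts the choice of $h$.

Extend each $g_i$ to a continuous map $G\to\R^{d+1}$ by Tietze's theorem, choosing $g_i$ arbitrarily if $X_i=\emptyset$. Every $L\in G$ lies in some $X_i$, and for this $i$ we have $g_i(L)\notin L$. This contradicts Lemma \ref{lemma:grassmann}.
\end{proof}

\section{Concluding remarks}

We do not prove the conjectures of B\'ar\'any--Larman and Tverberg--Vre\'cica in their exact form, and our bounds improve on the earlier ones only when $r$ is large compared to $d$. Some additive term is unavoidable in Theorem \ref{thm:cover}. Without it, the proof of Theorem \ref{thm:topological}, run without colors, would give the Topological Tverberg theorem for every $r$, which is false. It would be interesting to know whether $2D(D+1)$ can be replaced by $O(D)$. This would give $t(d,r)\leq r+O(d)$.

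For the volume, it remains open whether $2d(r-1)+1$ convex bodies always suffice in Theorem \ref{thm:quantitative}, with a volume bound depending only on $d$.

\begin{thebibliography}{99}
\small

\bibitem{AH} R. Aharoni and P. Haxell, Hall's theorem for hypergraphs, \emph{J. Graph Theory} 35 (2000), 83--88.

\bibitem{AKS} S. Avvakumov, R. Karasev, and A. Skopenkov, Stronger counterexamples to the topological Tverberg conjecture, \emph{Combinatorica} 43 (2023), 717--727.

\bibitem{BHP} R. C. Baker, G. Harman, and J. Pintz, The difference between consecutive primes, II, \emph{Proc. London Math. Soc.} 83 (2001), 532--562.

\bibitem{BFL} I. B\'ar\'any, Z. F\"uredi, and L. Lov\'asz, On the number of halving planes, \emph{Combinatorica} 10 (1990), 175--183.

\bibitem{BKP} I. B\'ar\'any, M. Katchalski, and J. Pach, Quantitative Helly-type theorems, \emph{Proc. Amer. Math. Soc.} 86 (1982), 109--114.

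\bibitem{BL} I. B\'ar\'any and D. G. Larman, A colored version of Tverberg's theorem, \emph{J. London Math. Soc.} 45 (1992), 314--320.

\bibitem{BSS} I. B\'ar\'any, S. B. Shlosman, and A. Sz\H{u}cs, On a topological generalization of a theorem of Tverberg, \emph{J. London Math. Soc.} 23 (1981), 158--164.

\bibitem{BS} I. B\'ar\'any and P. Sober\'on, Tverberg's theorem is 50 years old: a survey, \emph{Bull. Amer. Math. Soc.} 55 (2018), 459--492.

\bibitem{Bjorner} A. Bj\"orner, Topological methods, in: \emph{Handbook of Combinatorics}, Elsevier, 1995, 1819--1872.

\bibitem{BFZ} P. V. M. Blagojevi\'c, F. Frick, and G. M. Ziegler, Barycenters of polytope skeleta and counterexamples to the topological Tverberg conjecture, via constraints, \emph{J. Eur. Math. Soc.} 21 (2019), 2107--2116.

\bibitem{BMZ} P. V. M. Blagojevi\'c, B. Matschke, and G. M. Ziegler, Optimal bounds for the colored Tverberg problem, \emph{J. Eur. Math. Soc.} 17 (2015), 739--754.

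\bibitem{DLHRS} J. A. De Loera, R. N. La Haye, D. Rolnick, and P. Sober\'on, Quantitative combinatorial geometry for continuous parameters, \emph{Discrete Comput. Geom.} 57 (2017), 318--334.

\bibitem{Dillon} T. Dillon, Quantitative selection theorems, arXiv:2508.16965.

\bibitem{Dolnikov} V. L. Dol'nikov, A generalization of the ham sandwich theorem, \emph{Math. Notes} 52 (1992), 771--779.

\bibitem{FJT} N. Frankl, A. Jung, and I. Tomon, The Quantitative Fractional Helly theorem, arXiv:2402.12268.

\bibitem{Frick} F. Frick, Counterexamples to the topological Tverberg conjecture, \emph{Oberwolfach Rep.} 12 (2015), 318--321.

\bibitem{FS} F. Frick and P. Sober\'on, The topological Tverberg problem beyond prime powers, arXiv:2005.05251.

\bibitem{Ivanov} G. Ivanov, A colorful quantitative Helly theorem for volume, arXiv:2609.25671.

\bibitem{IN} G. Ivanov and M. Nasz\'odi, Quantitative Steinitz theorem: a polynomial bound, \emph{Bull. London Math. Soc.} 56 (2024), 796--802.

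\bibitem{John} F. John, Extremum problems with inequalities as subsidiary conditions, in: \emph{Studies and Essays Presented to R. Courant}, Interscience, 1948, 187--204.

\bibitem{Karasev} R. N. Karasev, Tverberg's transversal conjecture and analogues of nonembeddability theorems for transversals, \emph{Discrete Comput. Geom.} 38 (2007), 513--525.

\bibitem{MW} I. Mabillard and U. Wagner, Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems, arXiv:1508.02349.

\bibitem{Ozaydin} M. \"Ozaydin, Equivariant maps for the symmetric group, preprint, 1987.

\bibitem{Quillen} D. Quillen, Homotopy properties of the poset of nontrivial $p$-subgroups of a group, \emph{Adv. Math.} 28 (1978), 101--128.

\bibitem{Roudneff} J.-P. Roudneff, Partitions of points into simplices with $k$-dimensional intersection. Part I: The conic Tverberg's theorem, \emph{European J. Combin.} 22 (2001), 733--743.

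\bibitem{SXS} S. Sarkar, A. Xue, and P. Sober\'on, Quantitative combinatorial geometry for concave functions, \emph{J. Combin. Theory Ser. A} 182 (2021), 105465.

\bibitem{Tverberg} H. Tverberg, A generalization of Radon's theorem, \emph{J. London Math. Soc.} 41 (1966), 123--128.

\bibitem{TV} H. Tverberg and S. Vre\'cica, On generalizations of Radon's theorem and the ham sandwich theorem, \emph{European J. Combin.} 14 (1993), 259--264.

\bibitem{Volovikov} A. Yu. Volovikov, On a topological generalization of the Tverberg theorem, \emph{Math. Notes} 59 (1996), 324--326.

\bibitem{Vrecica} S. T. Vre\'cica, Tverberg's conjecture, \emph{Discrete Comput. Geom.} 29 (2003), 505--510.

\bibitem{Zivaljevic} R. T. \v{Z}ivaljevi\'c, The Tverberg--Vre\'cica problem and the combinatorial geometry on vector bundles, \emph{Israel J. Math.} 111 (1999), 53--76.

\bibitem{ZV90} R. T. \v{Z}ivaljevi\'c and S. T. Vre\'cica, An extension of the ham sandwich theorem, \emph{Bull. London Math. Soc.} 22 (1990), 183--186.

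\bibitem{ZV92} R. T. \v{Z}ivaljevi\'c and S. T. Vre\'cica, The colored Tverberg's problem and complexes of injective functions, \emph{J. Combin. Theory Ser. A} 61 (1992), 309--318.

\end{thebibliography}

\end{document}
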